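\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\n}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\pd}{\partial}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tg}{\tilde{g}}
\DeclareMathOperator{\Res}{Res}
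\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}

\title[Invariant subvarieties of isomonodromy equations]{Invariant
subvarieties of isomonodromy equations and the transcendence of their
solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the isomonodromy equations for irreducible connections on the
projective line with one singularity of parahoric formal type and at most one
regular singularity. The rank, slope and exponents are arbitrary. We prove
that every invariant subvariety, over any differential field, is symplectic.
Consequently, every solution has even transcendence degree, and no
non-algebraic solution is classical. This extends the theorem of Kolchin,
Kovacic and Nishioka on the first Painlev\'e equation to systems of arbitrary
order. We prove the same results for the nonabelian Gauss--Manin connection
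over the moduli space of curves when the rank is at most the genus.
\end{abstract}
\maketitle

\section{Introduction}

Painlev\'e introduced his equations in the hope that their solutions would be
new functions, not obtainable from linear equations, first order equations, or
abelian functions. This was not proved until the late 1980s, in the work of
Nishioka and Umemura \cite{Ni,Um}. The difficulty is that one must control
every algebraic relation satisfied by a solution, with coefficients in a
differential field about which nothing is known.

For example, let $y$ satisfy the first Painlev\'e equation
\begin{equation}\label{P1}
y''=6y^2+x.
\end{equation}
The key fact, which goes back to Kolchin and Kovacic, is that for any
differential field $K\ni x$, the transcendence degree of $K(y,y')$ over $K$ is
$0$ or $2$. In other words, the phase plane contains no invariant curve. The
proof examines the weighted leading term of a hypothetical invariant
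polynomial. The other Painlev\'e equations have been treated in the same way,
one at a time; see \cite{UW}, and \cite{NP} for references and model-theoretic
consequences. The Malgrange groupoid gives another approach, which applies to
the general solution \cite{Cas}.

The Painlev\'e equations are the two-dimensional cases of the isomonodromy
equations. These were constructed by Jimbo, Miwa and Ueno \cite{JMU} for
unramified singularities. Bremer and Sage \cite{BS1,BS2} extended the
construction to singularities of parahoric formal type, such as the one
underlying \eqref{P1}. Painlev\'e's question makes sense for all of these
systems, but two obstacles appear in higher dimension. An invariant subvariety
need not be a hypersurface, so there is no single polynomial to examine.
Moreover, proper invariant subvarieties of positive dimension do exist, for
instance those coming from a reduction of the structure group. We know of no
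earlier theorem that constrains all invariant subvarieties in arbitrary rank.

In this paper, we show that the statement which survives is that
\emph{invariant subvarieties are symplectic}. We prove this for irreducible
connections on $\proj$ that contain a regular stratum at $\infty$ and have at
most a regular singularity at $0$ (Theorem~\ref{main}). There is no
restriction on the rank, the slope, the parahoric subgroup or the exponents.
The class includes the $(p,q)$ string equations for coprime $p$ and $q$, the
Noumi--Yamada systems of type $A^{(1)}_{2l}$, and the equations of semisimple
Frobenius manifolds. It follows that any finite set of solutions has even
transcendence degree over any differential field, and that adjoining classical
functions never lowers this degree (Corollary~\ref{classical}). The same holds
for irreducible connections of rank $n\le g$ on the universal curve of genus
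$g$ (Theorem~\ref{genus}).

Our substitute for the leading term of a polynomial is the limit of a
subvariety in a moduli space of Higgs bundles. The degeneration is that of
Deligne and Simpson \cite{Si2}, taken with the weighted $\Gm$-action used in
\cite{FN,BBMY}; see also \cite{IK} for moduli of ramified
$\lambda$-connections. It is well known that isomonodromy flows tend to
Hitchin flows \cite{Ch}, and this limit also appears in recent work on
invariant subvarieties in Teichm\"uller dynamics \cite{Inv}. What is new here
is a pair of opposite inequalities for the Hitchin map restricted to the
limit. Roughly speaking, its fibers are no larger than its image because the
symplectic form represents a positive Chern class. Its image is no larger than
its fibers because the flows have no common zero outside the central fiber.

Here is an outline of the paper. Sections~\ref{formal} and \ref{moduli}
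describe the formal types and the moduli spaces. In Section~\ref{deform}, we
introduce the isomonodromy equations and state the main theorem.
Section~\ref{limits} contains a general criterion for a subvariety to be
symplectic, and Section~\ref{proofs} applies it. Section~\ref{examples} gives
examples, including one which shows that the theorem fails if a second regular
singularity is allowed. We do not determine which even dimensions occur, and
we leave open the case of two irregular singularities and the case $n>g$.

\section{Formal types}\label{formal}

Fix positive integers $e,k,r$ with $\gcd(e,r)=1$, and set $n=ek$. Let
$F=\C((z^{-1}))$ and $E=F(w)$, where $w^e=z$, and write
$\vartheta=z\frac{d}{dz}$. The algebra $\ft=E^k$ acts on the $F$-vector space
$E^k$ by multiplication. We denote its primitive idempotents by $\chi_i$, and
we set $\ft^j=w^{-j}\C[[w^{-1}]]^k$ and $T^0=(\ft^0)^\times$. The lattices
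$\ft^j$ form a chain whose stabilizer is a uniform parahoric subgroup $P$ of
period $e$.

Given $t=(t_1,\dots,t_r)$ with $t_j=(t_{j,i})\in\C^k$, put $Q=\sum_j t_jw^j$.
We always assume that $t_rw^r$ is a regular semisimple $F$-linear endomorphism
of $E^k$. By \cite[Theorem 4.13]{BS1}, a formal connection that contains a
regular stratum $(P,r,\beta)$ is isomorphic to $E^k$ with an operator
\begin{equation}\label{type}
\vartheta+\vartheta(Q)+\theta,\qquad \theta\in\C^k.
\end{equation}

We let $M(t)$ be the moduli space of irreducible connections on $\Gm$ that
have formal type \eqref{type} at $\infty$ and a fixed regular singular formal
type at $0$. The latter may be trivial.

It will be convenient to normalize the exponents. Fix a $\Q$-linear map
$\ell:\C\to\Q$ with $\ell(1)=1$. Since $\theta_i$ only matters modulo
$\frac1e\Z$, we may assume that $0\le-\ell(\theta_i)<1/e$. At $0$, we use the
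logarithmic lattice for which the eigenvalues $\kappa$ of the residue $R$
satisfy $0\le\ell(\kappa)<1$. List the roots of the minimal polynomial of $R$
as $\kappa_1,\dots,\kappa_c$, with $\ell(\kappa_a)$ nondecreasing. The images
of the operators $(R-\kappa_1)\cdots(R-\kappa_a)$ form a decreasing flag, and
$R$ acts by $\kappa_a$ on its graded piece $\gr_a$. We fix the dimensions of
these pieces and write $u_0=(\kappa,\theta)\in\C^c\times\C^k$.

\begin{definition}
A \emph{framed $\lambda$-connection} of type $t$ consists of:
\begin{itemize}
\item a free $\C[z]$-module $V$ of rank $n$ with an operator $\n$ such that
$\n(fv)=\lambda\vartheta(f)v+f\n v$;
\item a $\n$-stable flag in $V/zV$ of the given dimensions such that $\n$ acts
by $\lambda\kappa_a$ on $\gr_a$;
\item an isomorphism $\phi:V\otimes F\to E^k$ that carries $\n$ to
$\lambda\vartheta+\vartheta(Q)+\lambda\theta+\tau$ for some $\tau\in\ft^1$.
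\end{itemize}
\end{definition}

The lattice $\phi^{-1}(\ft^0)$ extends $V$ to a bundle on $\proj$. For
$\lambda\neq0$, the residue theorem determines its degree, and we require the
same degree when $\lambda=0$. Let $\mathfrak{M}$ be the stack of such objects
with $\phi$ taken modulo $T^0$, and with $\lambda$ and $t$ allowed to vary.
The diagonalization in \cite[Theorem 4.13]{BS1} only uses the invertibility of
$\operatorname{ad}(t_rw^r)$ on the orthogonal complement of $\ft$, so it works
in families and for all $\lambda$. Thus, $\phi$ modulo $T^0$ amounts to a
level structure of finite depth, and $\mathfrak{M}$ is an algebraic stack
locally of finite type.

\section{Moduli spaces of $\lambda$-connections}\label{moduli}

In this section, we adapt some standard constructions to $\mathfrak M$.

\subsection{Stability}
If $V'\subset V$ is a $\n$-stable subbundle, then $\phi(V'\otimes F)$ is the
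sum of the factors of $E^k$ indexed by a subset $I$. For
$u=(\kappa',\theta')$, set
\[
\deg_uV'=\deg V'+\sum_a\kappa'_a\dim\gr_aV'
+\sum_{i\in I}\Big(\frac{e-1}{2}-e\theta'_i\Big).
\]
This is the parabolic degree when $\gr_a$ has weight $\kappa'_a$ and the
vector $w^{-j}\chi_i$, $0\le j<e$, has weight $j/e-\theta'_i$. Let $\U$ be the
rational affine space defined by $\deg_uV=0$. It contains $u_0$ by the residue
theorem. The rational point $\alpha=\ell(u_0)$ lies in every rational affine
subspace that contains $u_0$.

Choose a generic $\alpha'\in\U(\Q)$ close to $\alpha$, with the weights at $0$
strictly increasing. An object is \emph{stable} if $\deg_{\alpha'}V'<0$ for
all proper nonzero $V'$ as above. There are no strictly semistable objects,
and stable objects are $\alpha$-semistable. Their automorphisms are scalars,
so they have a coarse moduli space $\M$. The space $M(t)$ is open in the fiber
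of $\M$ over $(\lambda,t)=(1,t)$.

Langton's argument \cite{Lan,Yo} applies to $\mathfrak M$, since an elementary
modification along $V'$ merely rescales some factors of $E^k$. Hence $\M$ is
separated, and a family over a discrete valuation ring with stable generic
fiber can be modified to have stable special fiber.

Let $\mathcal L_i$ be the line bundle on $\mathfrak M$ with fiber
$\chi_i\ft^0/\chi_i\ft^1$. In additive notation, put
\[
\Th_u=-\det R\Gamma(V(-1))-\sum_a\kappa'_a\det\gr_a
-\sum_i\Big(\frac{e-1}{2}-e\theta'_i\Big)\mathcal L_i.
\]
Scalars act with weight $-\deg_uV$, so $u\mapsto\Th_u$ is an affine map
$\U(\Q)\to\Pic(\M)\otimes\Q$. We extend it to $\U(\C)$, and we use the same
notation for a line bundle and its first Chern class.

\begin{proposition}\label{ample}
The space $\M$ is quasi-projective, and $\Th_{\alpha'}$ is ample. There is a
morphism $\pi:\M\to\N$ to a quasi-projective scheme, quasi-finite on each
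$M(t)$, such that $\Th_\alpha$ is the pullback of an ample class.
\end{proposition}

\begin{proof}
Let $u$ be $\alpha$ or $\alpha'$, and let $N$ clear the denominators of the
weights. Pull $V$ back along $z=\zeta^N$, and allow a vector of weight $x$ to
have a pole of order $Nx$. The result is a $\mu_N$-equivariant bundle $\tV$ of
degree zero with a $\lambda$-connection whose poles are bounded. It is
semistable, because its Harder--Narasimhan filtration is equivariant. We
obtain a morphism $\pi_u$ to Simpson's moduli space of semistable
$\Lambda$-modules over the $\lambda$-line \cite{Si1}. The polarization in his
construction is a positive multiple of $-\det R\Gamma(\tV(-1))$. The direct
image of $\cO(-1)$ under the cover is $\cO(-1)^N$, and a graded piece of
weight $x$ contributes $Nx$ further times to the determinant. Therefore, this
class pulls back to $N\Th_u$.

If $V$ is $u$-stable, then $\tV$ is polystable, and it has only finitely many
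equivariant structures up to isomorphism. It follows that $(\pi_{\alpha'},t)$
is quasi-finite on $\M$ and that $\pi=\pi_\alpha$ is quasi-finite on $M(t)$.
Simpson's boundedness theorem shows that $\M$ is of finite type, and the first
statement follows from Zariski's main theorem.
\end{proof}

\subsection{The two-form}
We will need the cohomology class of the usual symplectic form.

\begin{proposition}\label{form}
There is a natural two-form $\om$ on $\M$, relative to $(\lambda,t)$, whose
pullback to any manifold mapping to a fiber is closed and has class
$\lambda\Th_{u_0}$.
\end{proposition}

\begin{proof}
Consider framed $\lambda$-connections together with a formal trivialization at
$0$ adapted to the flag and a nonzero vector in $\det R\Gamma(V(-1))$. These
form a torsor over $\mathfrak M$ for $J=\Gm\times P_0\times T^0$, where $P_0$
is the parahoric subgroup of the flag.

We use the fact that $\lambda$-connections on bundles with level structure
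form the cotangent bundle of the stack of such bundles, twisted by $\lambda$
times the determinant of cohomology of $V\otimes\Omega^{1/2}$; see \cite{BeSc}
and \cite{BH,Mar}. This gives a tautological one-form $\mathsf a$ on the
torsor, invariant under the centrally extended loop algebras that change the
trivializations. Its value on $(x,Y_0,Y_\infty)\in\Lie J$ is
\[
\lambda x+\Res_0\Tr(Y_0[\n])\frac{dz}{z}
+\Res_\infty\Tr(Y_\infty[\n])\frac{dz}{z},
\]
where $[\n]$ is the matrix of $\n$. (The signs are fixed by the condition that
$\mathsf a$ vanish on infinitesimal automorphisms of $V$.) If $y\in\C^k$ is
the constant term of $Y_\infty$, this equals
\[
\lambda\Big(x+\sum_a\kappa_a\Tr(Y_0|\gr_a)
+\sum_i\Big(\frac{e-1}2-e\theta_i\Big)y_i\Big)+\Res_\infty\Tr(Y_\infty\,dQ).
\]
For fixed $(\lambda,t)$, this is a constant character of $\Lie J$. Hence
$d\mathsf a$ descends to $\M$, and by Chern--Weil theory its class is a
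universal nonzero multiple of the Chern class of that character. The last term
is a character of the pro-unipotent part of $T^0$ and does not contribute. We
take $\om$ to be the appropriate multiple of $d\mathsf a$.
\end{proof}

\subsection{The degeneration}\label{degen}
Let $s\in\Gm$ act on $\M$ by substituting $s^{-1}w$ for $w$ and multiplying
$\n$ by $s^r$. It sends $\lambda$ to $s^r\lambda$ and $t_j$ to $s^{r-j}t_j$,
and it multiplies $\om$ by $s^r$. It acts on $\tV$ by a rotation and a
rescaling, so it permutes the fibers of $\pi$.

Now fix $t$, and let $\X\to\mathbb A^1$ be the pullback of $\M$ along the
curve
\[
s\mapsto\big(s^r;\ s^{r-1}t_1,\dots,st_{r-1},t_r\big).
\]
Write $\X_s$ for its fibers. On the subscheme $s^r=0$, the operator $\n$ is a
Higgs field $\Phi$. Give $z$ and $y$ the degrees $e$ and $r$. Then
$\det(y-\Phi)$ has degree $rn$, and its top degree part is determined by
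$t_r$. The remaining terms define a map $h$ to the vector space $B$ of
polynomials of degree less than $rn$. This map is equivariant for an action on
$B$ with positive weights.

\begin{proposition}\label{proper}
The map $h:\X_0\to B$ is proper. For every $x\in\X_1$, the point $s\cdot x$
has a limit in $\X_0$ as $s\to0$.
\end{proposition}

\begin{proof}
By Langton's argument, it suffices in both cases to find a limit in
$\mathfrak M$.

The regularity of $t_r$ implies that the spectral curves $\det(y-\Phi)=0$ are
reduced and that they are completed, in a flat family, by $k$ smooth points
$\infty_1,\dots,\infty_k$. A point of $\X_0$ is a torsion-free sheaf of rank
one on the completed curve, together with a flag. Such sheaves and flags
extend over discrete valuation rings, which proves the first statement.

A bundle on $\proj$ with flags at two points is a direct sum of line bundles,
compatibly with the flags. Therefore, $V$ has a basis $v_1,\dots,v_n$, adapted
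to the flag at $0$, such that the leading terms in $w$ of the $\phi(v_l)$ form
an $F$-basis of $E^k$. Let $d_l$ be their degrees. The series
$s^{d_l}\phi(v_l)(s^{-1}w)$ are regular at $s=0$ and remain a basis there. In
this basis, the matrix of $s\cdot\n$ is regular at $s=0$. It is polynomial in
$z$ and satisfies the residue condition for $s\ne0$, hence also for $s=0$.
\end{proof}

\section{Integrable deformations}\label{deform}

Let $Y=w^j\chi_i$ with $1\le j\le r$. If we keep $(V,\n)$ fixed over $\C[z]$
and replace $\phi$ by $(1-\epsilon Y)\phi$, where $\epsilon^2=0$, then $Q$ is
replaced by $Q+\epsilon\lambda Y$. This operation commutes with $T^0$, so it
defines a vector field on $\M$ that lifts $\lambda\,\pd/\pd t_{j,i}$. When
$\lambda=1$, the deformation is trivial away from $\infty$, and the
trivializing gauge transformation has polar part $dQ$ in the frame $\phi$.
This is the integrability condition of \cite[Section 4]{BS2}. Thus, these
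vector fields are the isomonodromy equations, with the framings forgotten.

We will only need the case $j=1$, and we denote the corresponding vector
fields by $\xi_1,\dots,\xi_k$. They commute, and they satisfy
$s_*\xi_i=s^{-1}\xi_i$. They preserve $\om$ because $\mathsf a$ is invariant,
and they lift to the bundles $\gr_a$ and $\mathcal L_l$. The restriction of
$\xi_i$ to $\X_0$ is a vector field $X_i$ that annihilates $h$.

\begin{lemma}\label{nozero}
The vector fields $X_1,\dots,X_k$ have no common zero outside $h^{-1}(0)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the normalization of the completed spectral curve of a point
of $\X_0$. Near $\infty_i$, we have $y=\frac re t_{r,i}w^r+\tau_i$ with
$\tau_i\in w^{-1}\C[[w^{-1}]]$. Consider the form
\[
\eta=dy-\frac re\,y\,\frac{dz}{z}.
\]
It is regular over $z=0$, since $\Phi(0)$ is nilpotent. Near $\infty_i$, it
equals $d\tau_i-r\tau_i\,dw/w$, which is regular and is zero only if
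$\tau_i=0$. Thus, $\eta$ is holomorphic on $\Sigma$. If $h\neq0$, then some
$\tau_i$ is nonzero, and the component of $\Sigma$ through $\infty_i$ has
positive genus.

Suppose that $X_i$ vanishes at this point. Then there is an endomorphism
$\psi$ of the $\C[z]$-module $V$ that commutes with $\Phi$ and satisfies
$\phi\psi\phi^{-1}\in w\chi_i+\ft^0$. Since $\Phi$ is generically regular
semisimple, $\psi$ is a rational function on $\Sigma$. It is integral over
$\C[z]$, so its only pole is a simple pole at $\infty_i$. This is impossible
in positive genus.
\end{proof}

From now on, a \emph{differential field} is a field $K\supset\C$ with
commuting $\C$-linear derivations $\pd_1,\dots,\pd_k$. We suppose that $t$ has
entries in $K$, with
\[
\pd_it_{1,l}=\delta_{il}\qquad\text{and}\qquad\pd_it_j=0\quad(j>1).
\]
The field may have other derivations, for instance with respect to the
remaining $t_{j,i}$, but they play no role. The vector field $\xi_i$ lifts
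$\pd_i$ to a derivation of the $K$-scheme $M(t)$, and hence of $M(t)^m$. A
subvariety is \emph{invariant} if these derivations preserve its ideal. A
\emph{solution} is a point of $M(t)$ over a differential extension of $K$ that
is compatible with the derivations. The Zariski closure over $K$ of an
$m$-tuple $\mathbf y$ of solutions is invariant, and its dimension is the
transcendence degree $d(\mathbf y/K)$ of $K(\mathbf y)$ over $K$.

\begin{theorem}\label{main}
Let $K$ be an algebraically closed differential field, and let
$Z\subset M(t)^m$ be an irreducible invariant subvariety. Then $\dim Z$ is
even, and the sum of the forms $\om$ on the $m$ factors is nondegenerate on
the smooth locus of $Z$.
\end{theorem}

The proof is given in Section~\ref{proofs}. Let us call a differential
extension of $K$ \emph{classical} if it lies in a finite tower in which each
step is either strongly normal or of transcendence degree at most one. This
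allows algebraic functions, solutions of linear equations, substitutions into
abelian functions, and solutions of first order equations.

\begin{corollary}\label{classical}
Let $\mathbf y$ be a finite tuple of solutions, and let $K$ be any
differential field. Then $d(\mathbf y/K)$ is even, and
$d(\mathbf y/K')=d(\mathbf y/K)$ for every classical extension $K'$ of $K$. In
particular, a solution that is classical over $K$ is algebraic over $K$.
\end{corollary}

\begin{proof}
The first statement follows from the theorem applied to the algebraic closure
of $K$. An extension of transcendence degree at most one lowers $d$ by at most
one, so by parity it does not change $d$.

Now let $K'/K$ be strongly normal. Take a differential copy $L$ of $K'$ that
is free from $K'(\mathbf y)$ over $K$. By the definition of strong normality
\cite[Chapter VI]{Ko}, $LK'$ is generated over $L$ by finitely many constants.
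Adjoining them one at a time, we get
\[
d(\mathbf y/K)=d(\mathbf y/L)=d(\mathbf y/LK')\le d(\mathbf y/K')
\le d(\mathbf y/K).\qedhere
\]
\end{proof}

\section{Limits of subvarieties}\label{limits}

In this section, we work over $\C$ and use only the following properties of
$\X$. It need not be smooth.

\begin{definition}\label{conical}
A \emph{conical degeneration} is a quasi-projective scheme $\X$ with a
$\Gm$-action, a function $s$ of weight one, an integer $r\ge1$, and the
following data.
\begin{enumerate}
\item A proper equivariant map $h$ from $\X_0$ to a vector space $B$ with
positive weights, which extends to the subscheme $s^r=0$.
\item A rational affine space $\U$ and an affine map
$\U(\Q)\to\Pic(\X)\otimes\Q$, $u\mapsto\Th_u$, such that some $\Th_u$ is
ample. We call the classes $\Th_u-\Th_{u'}$ \emph{differences}.
\item A point $u_0\in\U(\C)$ and a relative two-form $\om$, homogeneous for
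$\Gm$, whose pullback to any manifold mapping to $\X_s$ is closed of class
$s^r\Th_{u_0}$.
\item A point $\alpha\in\U(\Q)$ that lies in every rational affine subspace
containing $u_0$, and a morphism $\pi$ from $\X$ to a quasi-projective scheme
such that the Chern class $\Th_\alpha$ is the pullback of an ample class. The
fibers of $\pi$ are permuted by $\Gm$, and $s$ and $h$ are constant on them.
\item Commuting vector fields $X_1,\dots,X_k$ on $\X_0$ that annihilate $h$,
preserve $\om$, and lift to multiples of the differences. They satisfy
$s_*X_i=s^{-1}X_i$ and have no common zero outside $h^{-1}(0)$.
\end{enumerate}
\end{definition}

Let $Z\subset\X_1$ be an irreducible closed subvariety. Write $\cZ$ for the
closure of $\Gm\cdot Z$ and $Z_s$ for its fibers.

\begin{theorem}\label{criterion}
Suppose that $Z_0$ is nonempty and that the $X_i$ are tangent to it. If
$\nu=\dim h(Z_0)$, then $\dim\pi(Z)=2\nu$, and $\om^\nu$ does not vanish
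identically on $Z$.
\end{theorem}

We first fix some notation. The scheme $Z_0$ has pure dimension $d=\dim Z$.
Set $f=d-\nu$, and choose a $\nu$-dimensional component $B'$ of the cone
$h(Z_0)$. Let $\Gamma$ be the fiber of the cycle $[Z_0]$ over a general point
$b_0\in B'$. It is a nonzero effective compact cycle of dimension $f$. The
polynomial
\[
p(u)=\Th_u^f\cdot\Gamma
\]
on $\U$ has rational coefficients, and it is nonzero because some $\Th_u$ is
ample. Let $\delta$ be its degree. On a first reading, one may take $\U$ to be
a point, so that $\delta=0$.

Let $W$ be a reduced component of $Z_0$ that dominates $B'$, and let $\tW$ be
its functorial resolution. The $\Gm$-action and the $X_i$ preserve $W$ and
lift to $\tW$ \cite[Section 4]{GKK}. A connected component $Y$ of the fiber of
$\tW$ over a general $b\in B'$ is a smooth projective variety of dimension
$f$. The holomorphic form $\om|_Y$ has class zero by (3), so it vanishes.
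Therefore, contracting $\om$ with a lift of a tangent vector to $B'$ gives a
well-defined map
\[
\sigma:T_bB'\to H^0(Y,\Omega^1_Y).
\]

\subsection{The first inequality}

\begin{lemma}\label{first}
Let $\gamma$ be a product of $f-j$ differences, and suppose that
$\Th_{u_0}^j\gamma\cdot\Gamma\neq0$. Then $j\le\nu$, and $\om^j\neq0$ on $Z$.
Moreover, for some $W$ and a Zariski dense set of fibers $Y$, there are forms
$\sigma_1,\dots,\sigma_j$ in the image of $\sigma$ with
\begin{equation}\label{nonzero}
\sigma_1\cdots\sigma_j\,\gamma\neq0\quad\text{in }H^{f-j}(Y,\Omega_Y^f).
\end{equation}
\end{lemma}

\begin{proof}
Choose linear functions $g=(g_1,\dots,g_\nu)$ on $B$ that are coordinates on
$h(Z_0)$ near $b_0$, and regard them as functions on $\X_0$. By (1), they have
local holomorphic extensions to $\X$ which agree modulo $s^r$. A partition of
unity gives smooth extensions $\tg_l$ to $\cZ$ such that
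\[
\bar\pd\tg_l=s^r\beta_l,
\]
where $\beta_l$ is a smooth, locally $\bar\pd$-exact $(0,1)$-form.

Let $U\subset\cZ$ be a small relatively compact neighborhood of the support of
$\Gamma$. Let $\mu=\varphi\,dg_1\cdots dg_\nu\,d\bar g_1\cdots d\bar g_\nu$ be
a smooth form on $\C^\nu$ with integral one, supported very close to $g(b_0)$.
Since $h$ is proper, we may arrange that $\tg$ avoids the support of $\mu$ on
$Z_0\cap\pd U$. Then the closed form $\tg^*\mu$ has compact support in
$Z_s\cap U$ for all small $s$. Represent the Chern classes by curvature forms
of type $(1,1)$. For small $s\ne0$, Stokes' theorem on a resolution of $Z_s$
gives
\begin{equation}\label{stokes}
\int_{Z_s\cap U}s^{-rj}\om^j\wedge\gamma\wedge\tg^*\mu
=\int_{Z_s\cap U}\Th_{u_0}^j\wedge\gamma\wedge\tg^*\mu.
\end{equation}
As $s\to0$, the currents $[Z_s]$ converge to $[Z_0]$ \cite{Ki}. The right side
therefore tends to $\Th_{u_0}^j\gamma\cdot\Gamma\ne0$. In particular,
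$\om^j\ne0$ on $Z_s$ for small $s$, and hence on $Z$ by homogeneity.

The form $\om^j\wedge\gamma$ has type $(f+j,f-j)$. Thus, only the component of
$\tg^*\mu$ of type $(\nu-j,\nu+j)$ contributes to the left side, and
$j\le\nu$. Expanding $d\tg_l=\pd\tg_l+s^r\beta_l$ and its conjugate, we see
that this component is $s^{rj}$ times a smooth form. Passing to the limit in
\eqref{stokes}, we obtain
\[
\sum_{|I|=j}\pm\int_{[Z_0]\cap U}\varphi(g)\,\om^j\wedge\gamma\wedge
\beta_I\wedge dg_{I^c}\wedge d\bar g_1\cdots d\bar g_\nu\neq0,
\]
where $I\subset\{1,\dots,\nu\}$. Hence one of these integrals is nonzero on
some $\tW$.

We compute it by integrating along the fibers. The integrand must contain $f$
holomorphic differentials in the fiber direction, and each factor of $\om$ or
of $\gamma$ supplies at most one. Consequently, the fiber integral is a
constant multiple of
\[
\varphi\sum_Y\int_Y\bigwedge_{l\in I}\sigma(\pd/\pd g_l)\wedge\gamma\wedge
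\beta_I.
\]
It is nonzero on an open set. Since $\beta_I|_Y$ is $\bar\pd$-closed,
\eqref{nonzero} follows.
\end{proof}

\subsection{The second inequality}

\begin{lemma}\label{second}
We have $\nu=f-\delta$.
\end{lemma}

\begin{proof}
Some derivative of $p$ of order $\delta$ is a nonzero constant. Thus, there is
a product $\gamma$ of $\delta$ differences with
$\Th_{u_0}^{f-\delta}\gamma\cdot\Gamma\neq0$. Lemma~\ref{first} gives
$f-\delta\le\nu$ and a component $W$ that satisfies \eqref{nonzero} with
$j=f-\delta$. It remains to prove that $\nu\le f-\delta$, and we may assume
that $\nu>0$.

\emph{Step 1: a family of abelian varieties.}
For a geometric generic fiber $Y$, let $G\subset\operatorname{Aut}^0(Y)$ be
the smallest algebraic subgroup whose Lie algebra contains the $X_i$. It is
connected and commutative. The stabilizer of the isomorphism class of a line
bundle $L$ is an algebraic subgroup, and its Lie algebra consists of the $v$
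with $\iota_vc_1(L)=0$ in $H^1(Y,\cO_Y)$. It follows from (5) that
\begin{equation}\label{contract}
\iota_v\gamma=0\qquad\text{for all }v\in\Lie G.
\end{equation}
Here, $\iota_v$ acts as an antiderivation of $\bigoplus H^q(Y,\Omega^{q'}_Y)$.

Choose a closed orbit $A=G/H\subset Y$. It is an abelian variety, say of
dimension $a$. The value of a holomorphic one-form on $v\in\Lie G$ is constant
on $Y$, so it only depends on the image of $v$ in $\Lie A$. By the
Nishi--Matsumura theorem \cite{Mat}, the kernel of
$G\to\operatorname{Alb}(Y)$ is affine. Hence every linear functional on
$\Lie A$ comes from a holomorphic one-form on $Y$.

All of this spreads out over a connected finite \'etale cover $S$ of a smooth
open set $\{q\neq0\}\subset B'$, where $q$ is a polynomial with $q(0)=0$.

\emph{Step 2: $a\le f-\delta$.}
Choose $v_1,\dots,v_a\in\Lie G$ and holomorphic one-forms
$\eta_1,\dots,\eta_a$ dual to them. By \eqref{contract},
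$\gamma=\pm\iota_{v_1}\cdots\iota_{v_a}(\eta_1\cdots\eta_a\gamma)$. Since
$\gamma\neq0$, the class
$\eta_1\cdots\eta_a\gamma\in H^\delta(Y,\Omega_Y^{a+\delta})$ is nonzero, so
$a+\delta\le f$.

\emph{Step 3: the family depends on only $a$ parameters.}
For $v\in\Lie G$, the form $\iota_v\om$ is the pullback of a covector
$\varpi(v)$ on $S$. This defines a bundle map $\varpi:\Lie A\to T^*S$. We
claim that it is injective wherever \eqref{nonzero} holds. Suppose that
$\varpi(v)=0$ and that $\eta(v)=1$ for a holomorphic one-form $\eta$. The
class $C$ in \eqref{nonzero} satisfies $\iota_vC=0$, and $\eta C=0$ for degree
reasons. Therefore, $C=\iota_v(\eta C)=0$, a contradiction. After shrinking
$S$, we may assume that $\varpi$ is injective everywhere.

We now construct action coordinates, as for an integrable system \cite{DM}. If
$v$ is a local section of $\Lie G$, its time-one flow pulls $\om$ back to
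$\om+d\varpi(v)$. Hence $\varpi(v)$ is closed when $\exp(v)=1$, and also when
$v=X_i$. The kernel of the exponential map of $G$ maps onto a subgroup of
finite index in the period lattice of $A$. Thus, $\varpi$ sends all local
sections of this lattice to closed forms.

Choose $a$ of them that form a basis of $\Lie A$, and write their images as
$dx_1,\dots,dx_a$. Then $x=(x_1,\dots,x_a)$ is a local submersion. If
$\sum c_l\,dx_l$ is closed, its primitive is locally a function of $x$, and so
are the $c_l$. We conclude that the period matrix of $A$ and the coordinates
of the $X_i$ in $\Lie A$ are locally functions of $x$.

\emph{Step 4: $\nu\le a$.}
Fix a K\"ahler form on $\tW$ that represents an ample class. On each orbit
$A$, take the translation invariant metric in the same class, and define a
smooth function on $S$ by
\[
\rho=\sum_i\|X_i\|^2.
\]
The polarization is locally constant on the period lattice. By Step 3, $\rho$
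is locally a function of $x$, so its Levi form has rank at most $a$
everywhere.

Let $|\cdot|$ be a continuous function on $B$, positive away from $0$, with
$|s\cdot b|=|s||b|$. We write $b$ both for a point of $S$ and for its image in
$B$. The number $\rho(b)$ is the average over $A$ of the sum of the squared
K\"ahler lengths of the $X_i$. This sum is continuous and positive on the
compact set $\{|h|=1\}\subset\tW$, by (5). We can move any $A$ into that set
using $\Gm$, which preserves the K\"ahler class and rescales the $X_i$. It
follows that
\[
c_1|b|^2\le\rho(b)\le c_2|b|^2
\]
for some positive constants $c_1$ and $c_2$.

Let $\|\cdot\|$ be a Euclidean norm on $B$, and consider
\[
\rho_\epsilon=\rho-\epsilon\big(\|b\|^2+\log|q(b)|\big)
\]
on $\{b\in S:|b|\le1\}$. It tends to $+\infty$ as $q\to0$, so it attains a
minimum. Since $B'$ is a cone, this set has an interior point at which
$\rho<c_1/2$, while $\rho\ge c_1$ on $|b|=1$. For small $\epsilon>0$, the
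minimum is therefore attained in the interior. At that point, the Levi form of
$\rho$ dominates that of $\epsilon\|b\|^2$, so it has rank $\nu$. Hence
$\nu\le a\le f-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
We have just applied Lemma~\ref{first} with $j=f-\delta=\nu$, so
$\om^\nu\neq0$ on $Z$. The same lemma shows that
$\Th_{u_0}^j\gamma\cdot\Gamma=0$ whenever $j>\nu$. In other words, all
derivatives of $p$ of order less than $\delta$ vanish at $u_0$, and $p$ is
homogeneous of degree $\delta$ about $u_0$.

We claim that $p$ is also homogeneous about $\alpha$. This is clear if
$\delta=0$. Otherwise, the derivatives of order $\delta-1$ cut out a rational
affine subspace, which contains $u_0$ and hence $\alpha$. The derivative of
$p$ in the direction $\alpha-u_0$ is then homogeneous of degree $\delta-1$,
and all of its derivatives of order $\delta-1$ vanish. It is therefore zero,
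which proves the claim.

Thus, for products $\gamma$ of differences, $\Th_\alpha^j\gamma\cdot\Gamma$
vanishes when $j>\nu$ and is sometimes nonzero when $j=\nu$. There is an ample
class equal to $\Th_\alpha$ plus a difference, and $\Th_\alpha$ is the
pullback of an ample class by $\pi$. It follows that $\pi$ maps the support of
$\Gamma$ to a set of dimension $\nu$. Since $h$ is constant on the fibers of
$\pi$, the maximum of $\dim\pi(W)$ over the components $W$ that dominate $B'$
is $2\nu$.

Choose a point $x$ over $b_0$ on a component that attains the maximum. The
fiber of $\pi|_{\cZ}$ through $x$ lies in the support of $\Gamma$, so it is
compact. Hence $\pi$ is proper from some neighborhood $U\subset\cZ$ of this
fiber to a neighborhood of $\pi(x)$. We may assume that $U$ only meets
components of $Z_0$ that dominate $B'$. By Remmert's theorem, $\pi(U)$ is
analytic, of pure dimension $\dim\pi(\cZ)=\dim\pi(Z)+1$. The zero set of $s$
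in it is $\pi(U\cap Z_0)$, which has dimension $2\nu$. Therefore,
$\dim\pi(Z)=2\nu$.
\end{proof}

\section{Invariant subvarieties}\label{proofs}

\subsection{The projective line}

\begin{proof}[Proof of Theorem~\ref{main}]
Form the family of Section~\ref{degen} over $K$, and let $\X$ be its $m$-fold
fiber product over the $s$-line. Replace $Z$ by its closure in $\X_1$.

Extend $\pd_i$ to $K[s]$ by $\pd_is=0$. We have
\[
s\pd_i(s^{r-1}t_{1,l})=s^r\delta_{il}\qquad\text{and}\qquad
\xi_i(t_{1,l})=\lambda\delta_{il}.
\]
Hence $s\pd_i$ and $\xi_i$ together define a derivation $D_i$ of $\X$. Over
$s\ne0$, the action identifies $\X$ with $\Gm\times\X_1$. Since
$s_*\xi_i=s^{-1}\xi_i$, it identifies $D_i$ with $s$ times the isomonodromic
lift of $\pd_i$. Therefore, $D_i$ preserves the ideal of $\cZ$. Modulo $s$,
the derivation $D_i$ is $K$-linear and equals the diagonal vector field $X_i$.
Thus, the $X_i$ are tangent to $Z_0$.

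We now forget the derivations of $K$. All the data are defined over a
countable algebraically closed subfield, which we embed in $\C$ over
$\Q(u_0)$. Propositions~\ref{ample}, \ref{form} and \ref{proper} and
Lemma~\ref{nozero} show that $\X$ is a conical degeneration, with $(\pi,s)$ as
the morphism in (4). Note that each condition passes to the fiber product. By
Proposition~\ref{proper}, $Z_0$ is nonempty. Since $\pi$ is quasi-finite on
$M(t)^m$, Theorem~\ref{criterion} shows that $\dim Z=2\nu$ and that
$\om^\nu\neq0$ on $Z$.

Finally, return to the original $Z\subset M(t)^m$. The flows preserve $\om$,
so the zero locus of $\om^\nu$ in the smooth locus of $Z$ is invariant. If it
were nonempty, its components would have odd dimension $2\nu-1$. This
contradicts what we have just proved.
\end{proof}

\subsection{Curves of higher genus}
Let $C$ be a smooth projective curve of genus $g\ge2$ over an algebraically
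closed field $K\supset\C$ with commuting derivations $\pd_1,\dots,\pd_k$. We
assume that their Kodaira--Spencer classes span $H^1(C,T_C)$, as they do for
the universal curve. Isomonodromy lifts the $\pd_i$ to the moduli space $M(C)$
of irreducible connections of rank $n$ on $C$. This is the nonabelian
Gauss--Manin connection \cite{Si2}.

\begin{theorem}\label{genus}
If $n\le g$, then Theorem~\ref{main} and Corollary~\ref{classical} hold with
$M(C)$ in place of $M(t)$.
\end{theorem}

The bound comes from the following variant of an estimate of Landesman and
Litt \cite[Section 5]{LL}.

\begin{lemma}\label{trace}
Let $\psi:\Sigma\to C$ be a map of degree $n'\le g$ from a connected smooth
projective curve, and let $0\neq\eta\in H^0(\Sigma,\psi^*\Omega_C)$. Then
$\Tr(\eta\eta')\in H^0(C,\Omega_C^{\otimes2})$ is nonzero for some
$\eta'\in H^0(\Sigma,\Omega_\Sigma)$.
\end{lemma}

\begin{proof}
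Let $\mathcal K$ and $\mathcal Q$ be the kernel and image of the nonzero map
$\psi_*\Omega_\Sigma\to\Omega_C^{\otimes2}$ given by $\Tr(\eta\,\cdot)$. Write
$\deg\mathcal Q=2g-2+l$. If the map is zero on global sections, the long exact
sequence gives $h^1(\mathcal K)=\chi(\mathcal Q)+1=g+l$.

By duality, this is the number of independent sections of
$\mathcal K^\vee\otimes\Omega_C$, which is the quotient of $\psi_*\cO_\Sigma$
by a line bundle of degree $-l$. Subsheaves of $\psi_*\cO_\Sigma$ have degree
at most zero, since their pullbacks to a Galois closure embed in a trivial
bundle. Hence the subsheaf generated by these sections has degree at most $l$
and rank at most $n'-1$. For a globally generated bundle, $h^0$ is at most the
degree plus the rank. We get $g+l\le l+n'-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
We construct a conical degeneration with $r=1$ and $s=\lambda$. Let $\N$ be
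the moduli space of semistable $\lambda$-connections of rank $n$ and degree
zero. Its Hitchin map is proper, and $\Gm$-orbits have limits as $\lambda\to0$
\cite{Si1,Si2}. Its polarization is a positive multiple of the class
$\Th=-\det R\Gamma(V\otimes\Omega_C^{1/2})$.

Fix $x\in C$. Let $\X$ parametrize semistable $(V,\n)$ together with a line
$L\subset V_x$ that lies in no proper invariant subbundle of degree zero. This
is the quotient of a projective bundle over Simpson's parameter scheme, for a
small perturbation of his linearization. It is projective over $\N$, and its
objects have only scalar automorphisms. Set $\Th_u=\Th+u(\det V_x-nL)$, which
is ample for small $u>0$, and take $u_0=\alpha=0$. The construction in
Proposition~\ref{form} now has no residue terms, so $\om$ has class
$\lambda\Th$. This gives conditions (1)--(4).

Choose a point $x'\neq x$. Lift $\pd_i$ to the affine curve $C\setminus x'$,
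preserving $x$, and to the formal disk at $x'$. The two lifts differ by a
vector field $v_i$ on the punctured disk, which represents the
Kodaira--Spencer class. The isomonodromic lift of $\lambda\pd_i$ reglues $V$
by $1+\epsilon\n_{v_i}$, so it is regular on $\X$. At $\lambda=0$, it becomes
the vector field $X_i$ that reglues $V$ by $1+\epsilon\Phi(v_i)$. These are
the commuting Hitchin flows of the Hamiltonians
$\frac12\Res_{x'}v_i\Tr\Phi^2$; compare \cite{Ch}. They leave $L\subset V_x$
unchanged and have the required weight.

Suppose that all the $X_i$ vanish at a point with $\Phi$ not nilpotent. Let
$\Sigma$ be the normalization of a component of the reduced spectral curve on
which the eigenvalue $\eta$ is nonzero. Each $\Phi(v_i)$ is a difference of
endomorphisms that commute with $\Phi$ and are regular on $C\setminus x'$ and
on the disk, respectively. Take their traces on the generalized
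$\eta$-eigenspace. These are integral over $\cO_C$, so they are regular on the
corresponding parts of $\Sigma$. Thus, $\eta(v_i)$ is zero in
$H^1(\Sigma,\cO_\Sigma)$. By Serre duality, $\Tr(\eta\eta')$ pairs to zero
with every $v_i$ for all holomorphic $\eta'$. This contradicts
Lemma~\ref{trace}, so (5) holds.

Given an invariant $Z\subset M(C)^m$, the closure of its inverse image in
$\X_1^m$ is irreducible and invariant. The form $\om$ on it is pulled back
from $Z$, and its image under $\pi$ has dimension $\dim Z$. We now conclude as
in the proof of Theorem~\ref{main}.
\end{proof}

\section{Examples}\label{examples}

When $k=1$, the group $P$ is an Iwahori subgroup. Every connection with formal
type \eqref{type} is then irreducible, and there is a single independent
variable $x=t_1$. Corollary~\ref{classical} therefore applies to every
solution of the resulting ordinary differential equation, for all values of
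the parameters. If there is no singularity at $0$ and $r=n+q$, this is the
string equation for a pair of differential operators of coprime orders $n$ and
$q$ \cite{Mo}. Its order is $(n-1)(q-1)$, and $(n,q)=(2,3)$ gives \eqref{P1}.
If $n$ is odd, $r=2$, and there is a regular singularity at $0$, we obtain the
Noumi--Yamada system of type $A^{(1)}_{n-1}$ \cite{No}.

When $e=r=1$, the connection is $\vartheta+zt_1+R$ with $t_1$ diagonal. The
isomonodromy equations are dual to the Schlesinger equations with residues of
rank one \cite{Ha}. The condition that $R$ be skew-symmetric is invariant, and
it gives the equations of semisimple Frobenius manifolds \cite{Du}. Such loci
show that a transcendence degree need not be either zero or maximal.

We close with two examples concerning the hypotheses. The second Painlev\'e
equation has $(e,k,r)=(1,2,3)$. Its Riccati solutions have transcendence
degree one, and they correspond to reducible connections. Thus, irreducibility
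cannot be dropped.

Nor can one allow a second regular singularity. Let $\Sigma$ be the genus one
curve $v^3=z(z-1)$. Take an isomonodromic family of rank one connections on
$\Sigma$ whose only pole is at infinity, with formal type $d+d(xz^{1/3})$. Its
direct image on $\proj$ is irreducible, with $(e,k,r)=(3,1,1)$ at $\infty$ and
exponents $0,\frac13,\frac23$ at each of the points $0$ and $1$. The only
deformation parameter of this system is $x$. Let $K$ be a differential field
over which the family is defined, and let $c$ be a constant that is
transcendental over $K$. Adding $c\,dz/v^2$ to the rank one connection gives a
new solution, whose transcendence degree over $K$ is one.

\end{document}
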